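# Lagrange's theorem fails for Brun's continued fraction algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $d\ge 9$ there are bases of totally real number fields of degree $d$ whose Brun continued fraction expansion is not eventually periodic. Such bases exist in every totally real field of odd degree at least 9. The same bases have non-periodic expansions under the modified Jacobi–Perron algorithm and under Poincaré's algorithm. The proof uses a time-reversal symmetry to show that a period would force a certain unimodular lattice to be isometric to $\mathbb Z^d$. We then construct bases for which this is impossible.

## 1. Introduction

By Lagrange's theorem, the Euclidean algorithm applied to a basis of a real quadratic field is eventually periodic. Hermite asked for an analogue in higher degree. The classical candidates are the algorithms of Jacobi and Perron, Poincaré, Brun, and Selmer (see [Sch]). For each of them the basic question is:

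> Does every positive basis of a real number field of degree $d$ have an eventually periodic expansion?

We answer this question negatively for Brun's algorithm [Br].

### Previous results

Many families with periodic Jacobi–Perron expansion are known [Ber], and every real cubic field has a basis with such an expansion [DP]. Karpenkov constructed a new algorithm, the $\sin^2$-algorithm, which also uses the conjugates of its input. He proved that it is periodic for totally real cubic vectors [K1], and recently for all other cubic vectors [K2].

The classical algorithms are expected to fail. The evidence is numerical: see [EH] for the Jacobi–Perron algorithm and [KST] for Brun's. The introduction of [K1] lists the cubic question as open for both. Řada, Starosta and Kala [RSK] found obstructions to *pure* periodicity, but these do not exclude a preperiod.

An algorithm that does not converge can fail for simple reasons. Brun's algorithm, however, converges in every dimension. To my knowledge, no basis of a number field of any degree had been proved to have a non-periodic expansion under any of the convergent classical algorithms of Jacobi–Perron, Brun, or Selmer.

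### The new result

Let $B=\{x_1>x_2>\dots>x_d\}$ be a set of positive real numbers, linearly independent over $\mathbb Q$. We consider three maps $B\mapsto TB$.

* **Additive Brun algorithm:** replace $x_1$ by $x_1-x_2$.
* **Multiplicative Brun algorithm:** replace $x_1$ by $x_1-\lfloor x_1/x_2\rfloor x_2$. Up to the order of the coordinates, this is Podsypanin's modified Jacobi–Perron algorithm, also called the multidimensional Gauss algorithm.
* **Poincaré's algorithm:** $TB=\{x_1-x_2,\ \dots,\ x_{d-1}-x_d,\ x_d\}$.

Each map commutes with positive scalars and preserves the $\mathbb Z$-span of $B$. The expansion of $B$ is *eventually periodic* if
$$T^{m+n}B=\varepsilon\,T^mB\qquad\text{for some } m\ge0,\ n\ge1,\ \varepsilon>0 .$$
List $T^nB$ as a column vector $x^{(n)}$, with any convention for the order. The *digits* of the expansion are the nonnegative integer matrices $A_n$ defined by $x^{(n)}=A_nx^{(n+1)}$.

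Call a number field $K\subset\mathbb R$ of degree $d$ *symmetric* if it is generated by an eigenvalue of a symmetric $d\times d$ rational matrix. Such a field is totally real.

**Theorem 1.** *Let $K$ be a symmetric field of degree $d\ge9$. There is a $\mathbb Q$-basis of $K$, consisting of positive numbers, whose expansion is not eventually periodic under any of the three algorithms above. For both forms of Brun's algorithm, its digit sequence is not eventually periodic either.*

*The directions of such bases are dense in the positive cone of $\mathbb R^d$. These bases fall into infinitely many classes under $\mathrm{GL}_d(\mathbb Z)$ and scaling.*

**Corollary 2.** *The conclusions of Theorem 1 hold for every totally real field of odd degree $d\ge9$, and for infinitely many totally real fields of each even degree $d\ge10$. In particular, Lagrange's theorem fails for Brun's algorithm in every degree $d\ge 9$.*

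For example, the corollary applies to $\mathbb Q(\cos(2\pi/19))$. We do not settle the degrees $3\le d\le 8$, and the theorem does not cover Selmer's algorithm or the original Jacobi–Perron algorithm.

### Method

We start the algorithm at a basis that is orthonormal for a trace form. Passing to dual bases reverses time, so the orbit is symmetric about its starting point. A periodic orbit would have a second centre of symmetry, half a period later. For the bases we construct, this would produce a second lattice isometric to $\mathbb Z^d$.

However long the period is, there are only finitely many candidates for this second lattice, because the unit group is finite modulo squares. We arrange that none of them is isometric to $\mathbb Z^d$. This is possible for $d\ge9$, when the genus of $\mathbb Z^d$ also contains $E_8\oplus\mathbb Z^{d-8}$.

The duality in Lemma 3 is a form of the known natural extensions of these algorithms [AN, Sch, I]. The half-period argument is modelled on the classical symmetry of the continued fraction of $\sqrt D$. Lemma 5 adapts an argument of Chevalley [C], and Section 4 uses Kneser's method of neighbouring lattices.

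### Notation

Let $K=\mathbb Q(\theta)$ have degree $d$, where $\theta$ is an eigenvalue of a symmetric matrix $S\in M_d(\mathbb Q)$. The characteristic polynomial of $S$ is irreducible. Letting $\theta$ act as $S$ makes $\mathbb Q^d$ a one-dimensional vector space over $K$, which we identify with $K$.

The usual inner product becomes a positive definite form $b\colon K\times K\to\mathbb Q$. It has an orthonormal basis and satisfies $b(cx,y)=b(x,cy)$ for $c\in K$. Hence
$$b(x,y)=\operatorname{Tr}_{K/\mathbb Q}(\lambda xy)\qquad\text{for some }\lambda\in K^\times.$$
Inequalities between elements of $K$ always refer to the given inclusion $K\subset\mathbb R$.

A *lattice* is the $\mathbb Z$-span of a $\mathbb Q$-basis of $K$. It is *standard* if it has an orthonormal $\mathbb Z$-basis. A standard lattice $M$ has exactly $2d$ vectors of length one. It therefore has exactly one orthonormal basis consisting of positive numbers, which we denote by $B(M)$.

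## 2. A criterion for non-periodicity

In this section $T$ is the multiplicative Brun map or the Poincaré map. For a basis $B$ of $K$, let $B^*$ be its dual basis with respect to $b$. Then $B^{**}=B$ and $(cB)^*=c^{-1}B^*$ for $c\in K^\times$.

For Poincaré's algorithm, let $\Omega$ be the set of bases $B$ such that both $B$ and $B^*$ consist of positive numbers. For Brun's algorithm, require in addition that the largest element of $B^*$ is the one dual to the largest element of $B$.

In both cases $\Omega$ is stable under duality and under multiplication by positive elements of $K$. It contains every positive orthonormal basis.

**Lemma 3.** *If $B\in\Omega$, then $TB\in\Omega$ and $T\big((TB)^*\big)=B^*$. Consequently $T$ is a bijection of $\Omega$, with inverse $B\mapsto (T(B^*))^*$.*

*Proof.* Let $B=\{x_1>\dots>x_d\}$, and let $y_i$ be dual to $x_i$.

For Brun's algorithm, put $a=\lfloor x_1/x_2\rfloor\ge1$. In matching order,
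$$TB=\{x_1-ax_2,\ x_2,\ x_3,\dots,x_d\},\qquad (TB)^*=\{y_1,\ y_2+ay_1,\ y_3,\dots,y_d\}.$$
The largest elements are $x_2$ and $y_2+ay_1$, which are dual to each other. So $TB\in\Omega$. The second largest element of $(TB)^*$ is $y_1$. Since $0<y_2<y_1$, we have $\lfloor (y_2+ay_1)/y_1\rfloor=a$. Thus $T((TB)^*)=B^*$.

For Poincaré's algorithm,
$$(TB)^*=\{y_1,\ y_1+y_2,\ \dots,\ y_1+\dots+y_d\}.$$
These numbers are positive and increasing, and $T$ sends this set to $B^*$.

The identity shows that $B\mapsto(T(B^*))^*$ is a left inverse of $T$. Applied to $B^*$, it shows that this map is also a right inverse. ∎

**Proposition 4.** *Let $M$ be a standard lattice with the following property.*

> $(\ast)$ *Every positive $\varepsilon\in K$ with $\varepsilon M=M$ is the square of a positive $\eta\in K$ such that either $\eta M=M$ or $\eta M$ is not standard.*

*Then the expansion of $B(M)$ under $T$ is not eventually periodic.*

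*Proof.* Put $B_0=B(M)\in\Omega$ and $B_j=T^jB_0$ for $j\in\mathbb Z$. Since $B_0^*=B_0$, Lemma 3 gives
$$B_j^*=B_{-j}\qquad(j\in\mathbb Z).$$

Suppose that the expansion is eventually periodic. The scaling factor lies in $K$, and $T$ is injective on $\Omega$. So $B_n=\varepsilon B_0$ for some $n\ge1$ and some positive $\varepsilon\in K$. Take $n$ minimal. Then $B_{j+n}=\varepsilon B_j$ for all $j\in\mathbb Z$. Both $B_0$ and $B_n$ span $M$, so $\varepsilon M=M$.

Let $\eta$ be as in $(\ast)$. Put $k=\lfloor n/2\rfloor$ and $C=\eta^{-1}B_k$. Then
$$C^*=\eta B_{-k}=\eta\varepsilon^{-1}B_{n-k}=\eta^{-1}B_{n-k}.\tag{1}$$

*Suppose $n$ is odd.* Then (1) says $C^*=TC$. The matrix $Q$ expressing $C$ in terms of $C^*$, in matching order, is the Gram matrix of $C$. It is symmetric and has positive diagonal.

By the definition of $T$, the matrix $Q$ is also obtained from a non-diagonal unitriangular matrix by permuting rows and columns. Hence $Q$ has more than $d$ nonzero entries, and exactly one permutation contributes a nonzero term to $\det Q$. Choose $i\ne j$ with $Q_{ij}\ne0$. Then both the identity and the transposition $(i\,j)$ contribute nonzero terms, a contradiction.

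*Suppose $n$ is even.* Then (1) says $C^*=C$. So $C$ is a positive orthonormal basis of $\eta^{-1}M=\eta M$, and $\eta M$ is standard. By $(\ast)$ we get $\eta M=M$, and hence $C=B_0$. Thus $B_k=\eta B_0$ with $0<k<n$, which contradicts the minimality of $n$. ∎

It remains to construct a standard lattice satisfying $(\ast)$.

## 3. Congruences that force a unit to be a power

Let $E$ be the group of positive units of $\mathcal O_K$. It is free abelian of rank $d-1$. Write $E^n$ for its subgroup of $n$-th powers.

**Lemma 5.** *Let $n\ge2$ and $R>0$. There are distinct primes $p_1,\dots,p_s>R$, with $s\ge1$, and for each $j$ two distinct embeddings $\sigma_j,\tau_j\colon K\to\mathbb Q_{p_j}$, such that:*

1. *$p_j$ splits completely in $K$, and $-\sigma_j(\lambda)/\tau_j(\lambda)$ is a square in $\mathbb Q_{p_j}$;*
2. *if $\varepsilon\in E$ and $\sigma_j(\varepsilon)\equiv\tau_j(\varepsilon)\pmod{p_j}$ for all $j$, then $\varepsilon\in E^n$.*

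*Proof.* Let $F\subset\mathbb C$ be a finite Galois extension of $\mathbb Q$ containing $K$, $\sqrt{-1}$, and the square roots of all conjugates of $\lambda$. Let $w$ be the number of roots of unity in $F$. Put
$$c=2dw[F:K],\qquad m=cn,\qquad F'=F(\mu_m),$$
where $\mu_m$ is the group of $m$-th roots of unity.

*Step 1. If $\alpha\in F^\times$ is an $m$-th power in $F'$, then $\alpha^w$ is an $m$-th power in $F$.*

Write $\alpha=\beta^m$ with $\beta\in F'$. Let $\phi\in\operatorname{Gal}(F'/F)$ act on $\mu_m$ by $\zeta\mapsto\zeta^a$. Any $\psi\in\operatorname{Gal}(F'/F)$ satisfies $\psi\beta=\zeta\beta$ for some $\zeta\in\mu_m$. As the Galois group is abelian, $\psi$ multiplies both $\beta^a$ and $\phi\beta$ by $\zeta^a$. So $\beta^a/\phi\beta$ lies in $F$, and its $m$-th power is $\alpha^{a-1}$.

Let $g$ be the greatest common divisor of $m$ and all these integers $a-1$. Then $\alpha^g$ is an $m$-th power in $F$. Every $\phi$ fixes $\mu_g$ pointwise, so $\mu_g\subset F$ and $g\mid w$.

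*Step 2. If $\varepsilon\in E\setminus E^n$, there is an embedding $\sigma\colon K\to F$ such that $\sigma(\varepsilon)/\varepsilon$ is not an $m$-th power in $F'$.*

Otherwise $\prod_\sigma(\sigma(\varepsilon)/\varepsilon)=\pm\varepsilon^{-d}$ is an $m$-th power in $F'$, and so is $\varepsilon^{2d}$. Apply Step 1 and take the norm from $F$ to $K$. This gives $\varepsilon^c=\kappa^{cn}$ with $\kappa\in K$. Then $\kappa$ is a unit and $\varepsilon=|\kappa|^n\in E^n$, a contradiction.

*Step 3. Choice of the primes.*

The set $E\setminus E^n$ is a nonempty finite union of cosets $\varepsilon E^m$. For each such coset, choose a representative $\varepsilon$ and an embedding $\sigma$ as in Step 2. Put $\delta=\sigma(\varepsilon)/\varepsilon$.

The extension $F'(\delta^{1/m})/F'$ is Galois and nontrivial. By Chebotarev's theorem, infinitely many degree-one primes of $F'$ do not split completely in it. So there are arbitrarily large primes $p\nmid m$ with an embedding $\iota\colon F'\to\mathbb Q_p$ for which $\iota(\delta)$ is not an $m$-th power. By Hensel's lemma, the unit $\iota(\delta)$ is not an $m$-th power modulo $p$. Hence no $\varepsilon'\in\varepsilon E^m$ satisfies $\iota\sigma(\varepsilon')\equiv\iota(\varepsilon')\pmod p$.

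Take a different such prime $p>R$ for each coset, together with the embeddings $\iota\sigma$ and $\iota|_K$. This gives statement 2. Statement 1 holds because $F$ embeds in $\mathbb Q_p$. ∎

## 4. Prescribing which lattices are standard

From now on $d\ge9$. Fix a standard lattice $L$. Let $V$ be the quadratic space $(K,b)$, let $G=\operatorname{Spin}(V)$, and let $\mathbb A_f$ be the ring of finite adèles of $\mathbb Q$.

Write $V_p=V\otimes\mathbb Q_p$ and $M_p=M\otimes\mathbb Z_p$. A lattice is determined by its localizations. The group $G(\mathbb A_f)$ acts on lattices by $(gM)_p=g_pM_p$, with open stabilizers. We regard each $G(\mathbb Q_p)$ as a subgroup of $G(\mathbb A_f)$.

The group $G$ is simply connected and absolutely almost simple, and $G(\mathbb R)$ is compact. Since $d\ge5$, the group $G$ is isotropic over every $\mathbb Q_p$. We use the following standard theorems.

* **(F1)** The space $X=G(\mathbb Q)\backslash G(\mathbb A_f)$ is compact. It carries a $G(\mathbb A_f)$-invariant probability measure $\mu$, which is positive on nonempty open sets [PR, Ch. 5].
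* **(F2) Strong approximation.** For every prime $p$, the subgroup $G(\mathbb Q)G(\mathbb Q_p)$ is dense in $G(\mathbb R)\times G(\mathbb A_f)$ [PR, Thm. 7.12].
* **(F3) Howe–Moore theorem.** In a unitary representation of $G(\mathbb Q_p)$ with no nonzero invariant vector, all matrix coefficients tend to zero at infinity [HM].
* **(F4)** The image of $G(\mathbb Q_p)$ in $\mathrm O(V_p)$ consists of the elements of determinant one and trivial spinor norm. For odd $p$, any two self-dual $\mathbb Z_p$-lattices in $V_p$ are isometric [OM, §§55, 92].

**Lemma 6.** *There is $h\in G(\mathbb Q_3)$ such that $hL$ is not standard.*

*Proof.* Let $e_1,\dots,e_d$ be an orthonormal basis of $L$. Put $v=e_1+\dots+e_9$ and
$$N=\{x\in L: b(x,v)\equiv0 \bmod 3\}+\mathbb Z\,\frac v3 .$$
This lattice is integral and has the same covolume as $L$, so it is self-dual. It agrees with $L$ at all primes other than 3.

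A vector of $N\setminus L$ has its first nine coordinates either all in $\frac13+\mathbb Z$ or all in $-\frac13+\mathbb Z$. It follows that the only vectors of length one in $N$ are $\pm v/3$ and $\pm e_i$ for $i>9$. So $N$ is not standard.

By (F4), $N_3=h_0L_3$ for some $h_0\in\mathrm O(V_3)$. Consider the rational reflections in $e_1$, $e_1+e_2$ and $e_1+e_2+e_3$. They preserve $L_p$ for every $p\ne3$. They have determinant $-1$ and spinor norms $1,2,3$.

The classes of $2$ and $3$ generate $\mathbb Q_3^\times$ modulo squares. So there is a product $\gamma$ of these reflections for which $\gamma h_0$ has determinant one and trivial spinor norm. A lift $h\in G(\mathbb Q_3)$ of $\gamma h_0$ satisfies $hL=\gamma N$, which is not standard. ∎

**Lemma 7.** *Let $p_1,\dots,p_s$ be distinct primes greater than 3. Let $a_j\in G(\mathbb Q_{p_j})$ be such that $a_j^k$ tends to infinity as $k\to\infty$. Then there are integers $k_j\ge1$ and an element $g\in G(\mathbb Q_3)$ such that the lattice*
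$$M_\omega=g\,a_1^{\omega_1k_1}\cdots a_s^{\omega_sk_s}L,\qquad \omega\in\{\pm1\}^s,\tag{2}$$
*is standard if and only if $\omega=(1,\dots,1)$.*

*Proof.* Suppose $f\in L^2(X)$ is invariant under $G(\mathbb Q_p)$. As a function on $G(\mathbb A_f)$, it is left invariant under $G(\mathbb Q)$. It is also left invariant under $G(\mathbb Q_p)$, because that subgroup is normal. By (F2), $f$ is constant.

We may therefore apply (F3) to the functions of mean zero. For nonempty open sets $U,U'\subset X$ we obtain
$$\mu\big(Ua_j^{-k}\cap U'a_j^{k}\big)\longrightarrow\mu(U)\mu(U')>0\qquad(k\to\infty).\tag{3}$$

We claim that for any nonempty open sets $U_\omega\subset X$, indexed by $\omega\in\{\pm1\}^s$, there are $k_j\ge1$ for which the open set
$$\{x\in X:\ x\,a_1^{\omega_1k_1}\cdots a_s^{\omega_sk_s}\in U_\omega\text{ for all }\omega\}\tag{4}$$
is nonempty. This is trivial for $s=0$. For $s\ge1$, use (3) to choose $k_s$ so large that all the sets
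$$U_{(\omega',1)}\,a_s^{-k_s}\cap U_{(\omega',-1)}\,a_s^{k_s},\qquad\omega'\in\{\pm1\}^{s-1},$$
are nonempty. The claim follows by applying the induction hypothesis to these sets.

For $y\in G(\mathbb A_f)$, the isometry class of $yL$ depends only on the image of $y$ in $X$, and it is locally constant. Let $Y\subset X$ be the set where $yL$ is standard. Both $Y$ and $X\setminus Y$ are open. The first contains the identity coset, and the second is nonempty by Lemma 6.

Apply the claim with $U_{(1,\dots,1)}=Y$, and with $U_\omega=X\setminus Y$ for all other $\omega$. By (F2), the set (4) contains the image of some $g\in G(\mathbb Q_3)$. ∎

## 5. Proof of Theorem 1

### Choice of primes

Choose an integer $f\ge1$ with $f\mathcal O_K L\subset L$. Let $n_0$ be the order of $(\mathcal O_K/3f\mathcal O_K)^\times$. If $\eta\in E^{n_0}$, then both $\eta$ and $\eta^{-1}$ lie in $1+3f\mathcal O_K$. Hence
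$$\eta L=L\quad\text{and}\quad\eta\in1+3\mathcal O_K\qquad\text{for all }\eta\in E^{n_0}.\tag{5}$$

Choose $R\ge3$ so large that, for all $p>R$, we have $L_p=\mathcal O_K\otimes\mathbb Z_p$ and $\lambda$ is a unit of this ring. Apply Lemma 5 with this $R$ and with $n=2n_0$.

### The local lattices

Fix $j$ and write $p=p_j$. Identify $V_p$ with the algebra $\mathbb Q_p^d$ by means of the $d$ embeddings of $K$, listing $\sigma_j$ and $\tau_j$ first. Then $L_p=\mathbb Z_p^d$ and $b(x,y)=\sum_i\lambda_ix_iy_i$, with all $\lambda_i\in\mathbb Z_p^\times$.

By statement 1 of Lemma 5, there is $c\in\mathbb Z_p^\times$ with $c^2=-\lambda_1/\lambda_2$. The vectors
$$u=(1,c,0,\dots,0),\qquad u'=(1,-c,0,\dots,0)$$
are isotropic. We have $L_p=\mathbb Z_pu\oplus\mathbb Z_pu'\oplus W$, where $W$ is the $\mathbb Z_p$-span of the last $d-2$ coordinate vectors.

The map that fixes $W$ pointwise and sends $u\mapsto pu$, $u'\mapsto p^{-1}u'$ lies in $\mathrm{SO}(V_p)$. Its square has trivial spinor norm, so it lifts to an element $a_j\in G(\mathbb Q_p)$. The powers of $a_j$ tend to infinity. For $k\in\mathbb Z$ put
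$$\Lambda_j(k)=a_j^kL_p=\mathbb Z_p\,p^{2k}u\oplus\mathbb Z_p\,p^{-2k}u'\oplus W .$$

Multiplication by $z=(z_1,\dots,z_d)\in(\mathbb Z_p^\times)^d$ has unit determinant and preserves $W$. It acts on $u$ and $u'$ by
$$zu=\tfrac{z_1+z_2}2\,u+\tfrac{z_1-z_2}2\,u',\qquad zu'=\tfrac{z_1-z_2}2\,u+\tfrac{z_1+z_2}2\,u'.$$
For $k\ge1$ it follows that
$$z\Lambda_j(k)=\Lambda_j(k)\iff z_1\equiv z_2\pmod{p^{4k}}.\tag{6}$$
Multiplication by $(1,-1,1,\dots,1)$ exchanges $u$ and $u'$. Combined with (6), this gives
$$z_1\equiv-z_2\pmod{p^{4k}}\ \Longrightarrow\ z\Lambda_j(k)=\Lambda_j(-k).\tag{7}$$

### The global lattice

Apply Lemma 7 to $a_1,\dots,a_s$. The lattices (2) have localizations
$$(M_\omega)_{p_j}=\Lambda_j(\omega_jk_j),\qquad(M_\omega)_3=gL_3,\qquad(M_\omega)_p=L_p\ \text{ for all other }p.$$
Put $M=M_{(1,\dots,1)}$. This lattice is standard, and no other $M_\omega$ is. We verify $(\ast)$ for $M$.

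Let $\varepsilon\in K$ be positive with $\varepsilon M=M$. Then $\varepsilon\in E$. By (6), $\sigma_j(\varepsilon)\equiv\tau_j(\varepsilon)\pmod{p_j^{4k_j}}$ for all $j$. By statement 2 of Lemma 5, $\varepsilon=\eta^2$ with $\eta\in E^{n_0}$. We compute $\eta M$ at each prime.

* **At $p_j$.** The units $\sigma_j(\eta)$ and $\tau_j(\eta)$ have congruent squares modulo $p_j^{4k_j}$, and $p_j$ is odd. So $\sigma_j(\eta)\equiv\omega_j\tau_j(\eta)\pmod{p_j^{4k_j}}$ for some sign $\omega_j$. By (6) and (7), $\eta M_{p_j}=\Lambda_j(\omega_jk_j)$.
* **At 3.** By (5), $\eta^{3^t}\to1$ in $K\otimes\mathbb Q_3$ as $t\to\infty$. The stabilizer of $M_3$ is open, so it contains an odd power of $\eta$. It also contains $\eta^2$. Hence $\eta M_3=M_3$.
* **At any other prime $p$.** By (5), $\eta M_p=\eta L_p=L_p$.

Therefore $\eta M=M_\omega$, which either equals $M$ or is not standard. This proves $(\ast)$.

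By Proposition 4, the multiplicative Brun expansion and the Poincaré expansion of $B(M)$ are not eventually periodic.

The multiplicative Brun orbit is a subsequence of the additive one. An eventually periodic additive orbit contains only finitely many sets up to scaling, and this would force a repetition in the multiplicative orbit. So the additive expansion is not eventually periodic either.

### Digits

The assertion about digits follows from the next lemma. It is a standard consequence of the convergence of Brun's algorithm, and we include a proof.

**Lemma 8.** *For either form of Brun's algorithm, an expansion with eventually periodic digits is eventually periodic.*

*Proof.* Write $B_n=T^nB$. Each step replaces the largest element $x_1$ by $x_1-ax_2$ for some $a\ge1$.

Every element $z\in B_m$ eventually becomes the largest and is replaced. Otherwise the sum of the elements would decrease by at least $z$ at every step.

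For $N\ge m$, write $\max B_m$ as a nonnegative integer combination of $B_N$. We claim that its support contains $\max B_N$ and every element of $B_N$ created after time $m$. This follows by induction on $N$. If $x_1=\max B_N$ is in the support, then $x_1-ax_2$ and $x_2$ are both in the next support, and one of them is $\max B_{N+1}$. All other elements of the support remain in it.

So the support is all of $B_N$ when $N$ is large. Every element of $B_m$ equals $\max B_{m'}$ for some $m'\ge m$. Hence $A_m\cdots A_{N-1}$ has strictly positive entries for large $N$.

Now suppose that the digits have period $n$ from time $m$ on, and put $P=A_m\cdots A_{m+n-1}$. Some power of $P$ is strictly positive. By the Perron–Frobenius theorem, $\bigcap_kP^k\mathbb R_{\ge0}^d$ is the ray spanned by the positive eigenvector of $P$. This intersection contains $x^{(m)}$. So $x^{(m+n)}=P^{-1}x^{(m)}$ is proportional to $x^{(m)}$. ∎

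### Density

Let $H\subset G(\mathbb A_f)$ be an open subgroup fixing every $M_\omega$. By (F2), the group $\Delta=G(\mathbb Q)\cap G(\mathbb Q_3)H$ is dense in $G(\mathbb R)$.

For $\gamma\in\Delta$, the lattices $\gamma M_\omega$ again have the form (2), with the same $k_j$ and another $g\in G(\mathbb Q_3)$. Each $\gamma M_\omega$ is isometric to $M_\omega$. So the proof above shows that $\gamma M$ satisfies $(\ast)$.

Write $B(M)=\{x_1,\dots,x_d\}$. Let $\xi\in V\otimes\mathbb R$ be the nonzero vector such that $b(x,\xi)$ equals the real number $x$ for every $x\in K$. The elements of $B(\gamma M)$ are the absolute values of the real numbers
$$\gamma x_i=b(\gamma x_i,\xi)=b(x_i,\gamma^{-1}\xi).$$
These are the coordinates of $\gamma^{-1}\xi$ in an orthonormal basis. As $\gamma$ ranges over $\Delta$, the vectors $\gamma^{-1}\xi$ are dense in a sphere. This proves the density assertion.

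### Infinitely many classes

The order $\{c\in K:cM\subset M\}$ depends only on the class of $B(M)$ under $\mathrm{GL}_d(\mathbb Z)$ and scaling. By (6), $M_{p_1}$ is not a module over $\mathcal O_K\otimes\mathbb Z_{p_1}$. So the index of this order in $\mathcal O_K$ is divisible by $p_1>R$. Since $R$ may be taken arbitrarily large, infinitely many classes occur. This completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 2

Bender [Ben, Thm. 1] proved that a monic rational polynomial with only real roots and with a rational factor of odd degree is the characteristic polynomial of a rational symmetric matrix. So every totally real field of odd degree is symmetric.

Now let $d\ge 9$ be arbitrary, and let $p$ be an odd prime. The norm map $\mathbb F_{p^d}^\times\to\mathbb F_p^\times$ is surjective. So for some $\kappa\in\mathbb F_{p^d}^\times$, the form $\operatorname{Tr}(\kappa xy)$ on $\mathbb F_{p^d}$ has square determinant, and hence has an orthonormal basis. In that basis, multiplication by a generator of $\mathbb F_{p^d}$ is a symmetric matrix with irreducible characteristic polynomial.

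Lift this matrix to a symmetric integer matrix. An eigenvalue of the lift generates a symmetric field of degree $d$ in which $p$ is inert. Given finitely many fields of degree $d$, we obtain a new one by choosing $p$ to split completely in all of them. So there are infinitely many symmetric fields of degree $d$. ∎

## 7. Remarks

Condition $(\ast)$ is decidable. One computes the group of positive units preserving $M$, checks that its generators are squares in $K$, and counts the vectors of length one in $2^{d-1}$ lattices. A search through the orthonormal bases of $K$ therefore terminates with a certified non-periodic basis. We have not carried out such a search.

Proposition 4 uses only two properties of the algorithm: the time reversal of Lemma 3, and the fact that each step is given, up to permutations, by a non-identity unitriangular matrix. The same bases are therefore non-periodic for every homogeneous algorithm with these two properties.

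The criterion cannot settle the cubic case, because every positive definite unimodular lattice of rank at most 7 is isometric to $\mathbb Z^d$.
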